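\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\td}{\mathrm{d}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\m}{\mathfrak m}
\newcommand{\bQ}{\mathbf Q}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\grad}{grad}

\begin{document}

\title[Harmonic forms on instanton moduli spaces]{Harmonic forms on moduli spaces of instantons over the multi-Taub-NUT geometry}
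\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the finite energy harmonic forms on Cherkis' moduli spaces of $U(N)$ instantons over multi-Taub-NUT, for every rank and instanton number, when the bow has generic level and no Nahm poles. We prove that they lie in the middle degree and that their number is the Euler characteristic. As an application, we show that their generating function is a product of free fermion characters, and hence modular, as S-duality predicts.
\end{abstract}
\maketitle

\section{Introduction}

The S-duality conjecture asserts that the instanton sum of a suitable gauge theory on a four-manifold is a modular form \cite{VW}. On a gravitational instanton this leads to questions about $L^2$ harmonic forms. For the group $U(1)$ these forms live on the four-manifold itself. Baird and Kunduri \cite{BK} found that their number on the Chen-Teo geometry is the Euler characteristic, and that the resulting Maxwell partition function is not modular. For the group $U(N)$ the forms live on the moduli spaces of instantons, which are non-compact and of arbitrarily large dimension.

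The basic gravitational instanton of cubic volume growth is the $k$-centre Taub-NUT space. Here string duality makes a definite prediction, due to Dijkgraaf, Hollands, Su\l kowski and Vafa \cite{DHSV} and to Witten \cite{W2}: the $L^2$ harmonic forms on the $U(N)$ instanton moduli spaces should be counted by $Nk$ free chiral fermions. The moduli spaces in question are the \textbf{bow moduli spaces} of Cherkis \cite{Ch}, which we recall in \S\ref{bow}. We prove the prediction for all bows without Nahm poles. Write $\cH^i(M)$ for the space of $L^2$ harmonic $i$-forms on $M$.

\begin{theorem}\label{main}
Let $M$ be a bow moduli space of generic level, as in \S\ref{bow}. Then $\cH^i(M)=0$ unless $i=\frac12\dim_\R M$, and in that degree
$$\dim\cH^i(M)=\chi(M).$$
\end{theorem}

The generating function is evaluated in Corollary \ref{partition}. As a simple example, for $N=k=1$ the manifold $M$ is the Hilbert scheme of $v$ points on Taub-NUT. Its middle cohomology is zero for $v>0$, yet it carries one harmonic form for each partition of $v$.

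The study of harmonic forms on hyperk\"ahler moduli spaces began with Sen's conjecture for monopoles \cite{Sen}. Segal and Selby \cite{SS} observed that the image of $H^*_c\to H^*$ gives a lower bound. Hitchin \cite{H} proved vanishing outside the middle degree for many hyperk\"ahler quotients, and settled the count for Taub-NUT and for the forms constructed by Gibbons \cite{G}. Hausel, Hunsicker and Mazzeo \cite{HHM} treated fibred boundary metrics, which include multi-Taub-NUT. The closest results in higher dimensions are those of Kottke and Rochon \cite{KR} and Dimakis and Rochon \cite{DR}. They prove that the topological lower bound is sharp for Hilbert schemes of $\C^2$ and for generic quiver varieties, which is the conjecture of Vafa and Witten for ALE spaces. Bow moduli spaces are diffeomorphic to quiver varieties, but the example above shows that their metrics give a different answer.

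The proofs in \cite{KR,DR} rest on a compactification as a manifold with corners and on a pseudodifferential calculus. We use neither. Following Witten \cite{W1}, and Stern and Yi \cite{SY} in their count of dyons, we deform the de Rham operator by $t$ times a bounded Killing field. For $t>0$ the index is $\chi(M)$. The main difficulty is to show that no zero mode escapes to infinity as $t\to0$. We do this by attaching two holomorphic functions to each distant cluster of particles. They force a blow-down of the operator to be invariant under translations of the cluster, and a Liouville theorem follows.

The sections are arranged as follows.
\begin{itemize}
\item[\S\ref{bow}] We define the moduli spaces and describe their large scale geometry.
\item[\S\ref{L2}] We adapt Hitchin's argument to prove the vanishing statement.
\item[\S\ref{clusters}] We construct the holomorphic functions.
\item[\S\ref{deform}] We deform the de Rham operator and compute its index.
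\item[\S\ref{liouville}] We prove the Liouville theorem.
\item[\S\ref{count}] We prove Theorem \ref{main} and evaluate the partition function.
\end{itemize}
Two estimates are deferred to appendices.
\begin{itemize}
\item[\S\ref{apriori}] A priori bounds for the bow equations.
\item[\S\ref{hardy}] A weighted Hardy inequality.
\end{itemize}

\section{The bow metric}\label{bow}

\subsection{The moduli space}
Cut a circle with length coordinate $s$ at $k\ge1$ points $s_\sigma$, $\sigma\in\Z/k$. On the closed arc from $s_\sigma$ to $s_{\sigma+1}$ take a Hermitian bundle $E$ of rank $v_\sigma\geq0$. Fix \emph{levels} $\zeta_\sigma\in\R^3$, and $N\geq1$ distinct points $\lambda_i$ in the interiors of the arcs. Let $\sigma_i\in\{0,\dots,k-1\}$ label the arc containing $\lambda_i$. The \emph{junctions} $s_\sigma,\lambda_i$ divide the circle into \emph{segments} $\Sigma_j$, of length $\ell_j$, on which $E$ has rank $v(j)$. Superscripts $\pm$ denote limits from the right and left at a junction.

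A bow datum consists of a unitary connection $\nabla$ and Hermitian endomorphisms $X=(X_1,X_2,X_3)$, smooth on each closed segment, together with linear maps
$$I_i:\C\to E_{\lambda_i},\quad J_i:E_{\lambda_i}\to\C,\quad C_\sigma:E^-_{s_\sigma}\to E^+_{s_\sigma},\quad G_\sigma:E^+_{s_\sigma}\to E^-_{s_\sigma}.$$
Put $\nabla'=\nabla-X_1$, $\beta=X_2+iX_3$ and $\zeta^c=\zeta^2+i\zeta^3$. The bow equations on the segments, at $\lambda_i$, and at $s_\sigma$ are respectively
\begin{align}
\nabla'\beta&=0,&\nabla X_1&=\tfrac12[\beta,\beta^*],\label{nahm}\\
\beta^+-\beta^-&=IJ,&X_1^+-X_1^-&=\tfrac12(II^*-J^*J),\label{jump}\\
\begin{split}\beta^+&=CG+\zeta^c,\\ \beta^-&=GC,\end{split}&
\begin{split}X_1^+&=\tfrac12(CC^*-G^*G)+\zeta^1,\\X_1^-&=\tfrac12(C^*C-GG^*).\end{split}\label{edge}
\end{align}
Let $M$ be the space of solutions modulo unitary automorphisms of $E$. We assume throughout that the level is \emph{generic}, meaning that $\sum\theta_\sigma\zeta_\sigma\ne0$ for every non-zero integer vector with $0\le\theta_\sigma\le v_\sigma$. The gauge group then acts freely. Indeed, a non-trivial stabilizer would split off a summand with $I=J=0$, and taking traces around the circle shows that its ranks satisfy $\sum\theta_\sigma\zeta_\sigma=0$.

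Thus $M$ is a smooth hyperk\"ahler quotient \cite{Ch,NT}. Its metric and holomorphic symplectic form are induced by
\begin{gather*}
\int\big(|\delta\nabla'|^2+|\delta\beta|^2\big)\td s+\sum\big(|\delta I|^2+|\delta J|^2\big)+\sum\big(|\delta C|^2+|\delta G|^2\big),\\
\omega_\C=\int\tr(\delta\nabla'\wedge\delta\beta)\,\td s-\sum\tr(\delta I\wedge\delta J)-\sum\tr(\delta C\wedge\delta G).
\end{gather*}
Each oriented orthonormal \emph{frame} of $\R^3$ gives a description of this form, for the corresponding complex structure. As a complex manifold, $M$ is the Nakajima variety of the cyclic quiver with dimension vector $v$ and one framing line at each vertex $\sigma_i$ (\cite{Ta}, \cite[\S2]{NT}).

When $\sum\zeta_\sigma=0$, solutions correspond isometrically to $U(N)$ instantons on the Taub-NUT space whose successive centres differ by the $\zeta_\sigma$, and the $\lambda_i$ record the holonomy at infinity \cite{Ch,CLS}. Taking $\sum\zeta_\sigma\neq0$ gives the non-commutative deformation, which resolves the small instanton singularities. We will not use this interpretation.

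\subsection{A bounded Killing field}
The flow $\nabla\mapsto\nabla+i\tau$ is generated by a triholomorphic Killing field $\xi$. Its moment maps are $\pm\int\tr X_a\,\td s$, and $|\xi|^2\le\sum\ell_jv(j)$. After a gauge transformation the flow multiplies $I,J,C,G$ by phases. Its closure is therefore a compact torus, contained in an algebraic torus acting on the quiver variety. In particular the zero set $Z$ of $\xi$ satisfies $\chi(Z)=\chi(M)$. \emph{Invariant} will always mean invariant under this flow.

\subsection{The geometry at large scales}
Let $\rho=(1+\int|X|^2\td s)^{1/2}$, so that $|\td\rho|\le1$. We write $\lesssim$ for inequality up to a constant which is independent of the point of $M$ and of the scales involved. The following is proved in Appendix \ref{apriori}.

\begin{prop}\label{bounds}
Let $d(s)$ be the distance from $s$ to the nearest junction. Then
\begin{gather}
\sup|X|+\sum(|I|^2+|J|^2)+\sum(|C|^2+|G|^2)\lesssim\rho,\label{sup}\\
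|[X_a,X_b]|\lesssim(\rho+d^{-1})d^{-1}.\label{comm}
\end{gather}
\end{prop}

It follows that $\rho$ is proper and that $M$ is complete.

Let $Y=\prod_j\mathrm{Sym}^{v(j)}\R^3$. A function on $Y$ is called smooth if its lift to ordered configurations is smooth. For $y=(y_j)\in Y$ and $B\subset\R^3$ put
$$|y|^2=\sum_j\ell_j\sum_{p\in y_j}|p|^2,\qquad \m_B(y)=\sum_j\ell_j\,\#(y_j\cap B),\qquad x_B(y)=\sum_j\ell_j\sum_{p\in y_j\cap B}p.$$
We call $\m_B$ the \emph{mass} in $B$.

Let $R_n\to\infty$. We say that $m_n\in M$ \emph{converges to $y$ at scale $R_n$} if $X(s)/R_n$ approaches the conjugacy class of the diagonal triple with joint spectrum $y_j$, locally uniformly in the interior of each $\Sigma_j$. Every sequence with $\rho(m_n)\lesssim R_n$ has a convergent subsequence. Indeed, the limits of $X(s)/R_n$ commute by \eqref{comm}. They do not depend on $s\in\Sigma_j$, because in every frame the spectrum of $\beta$ is constant on $\Sigma_j$, and a finite configuration is determined by its plane projections. By dominated convergence, $\rho(m_n)/R_n\to|y|$.

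Let $\pi_R(m)$ be the vector of averages over the $\Sigma_j$ of $\re\tr (X/R)^\alpha$, where $\alpha$ runs over monomials of degree at most $\max(2,v(j))$. The corresponding power sums embed $Y$ in a Euclidean space. By Schwarz's theorem \cite{Sch}, every $f\in C_c^\infty(Y)$ extends to a function $\tilde f\in C_c^\infty$ on that space. Put $f_R=\tilde f\circ\pi_R$, an invariant function on $M$. The gradient of a conjugation invariant function at a diagonal triple is diagonal. Hence, if $m_n$ converges to $y$ at scale $R_n$,
\begin{equation}\label{cutoff}
f_{R_n}(m_n)\to f(y),\qquad\limsup R_n|\td f_{R_n}|(m_n)\lesssim|\td f|(y).
\end{equation}
For an open set $U\subset Y$, cut out by an open set $\tilde U$ of the Euclidean space, we write $M(U,R)=\pi_R^{-1}(\tilde U)$.

\section{$L^2$ cohomology and harmonic forms}\label{L2}

Let $D=\td+\td^*$, acting on complex forms. Since $M$ is complete, $D$ is essentially self-adjoint. Its $L^2$ kernel $\cH=\bigoplus\cH^i(M)$ consists of closed and co-closed forms.

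\begin{prop}\label{middle}
Every element of $\cH$ is invariant and has degree $\frac12\dim M$.
\end{prop}

\begin{proof}
The flow of $\xi$ changes $\alpha\in\cH$ by a harmonic form which is $\td$ of an $L^2$ form, since $\xi$ is bounded. This change is therefore zero.

For the degree we follow Hitchin \cite{H}, with a modification because $\omega_\C$ need not be exact. On the space of solutions, consider the gauge invariant 1-form
$$\tilde\vartheta=-\int\tr(\beta\,\delta\nabla')\td s+\sum\tr(J\delta I)+\sum\tr(G\delta C).$$
Its derivative is the pullback of $\omega_\C$. Integration by parts shows that its value on an infinitesimal gauge transformation $\epsilon$ is $-\sum\zeta^c_\sigma\tr\epsilon(s_\sigma^+)$. So its restriction to horizontal vectors is a 1-form $\vartheta$ on $M$ with $\omega_\C=\td\vartheta+\Omega$, where $\Omega$ is a constant linear combination of components of the curvature of the horizontal distribution. This curvature has type $(1,1)$ \cite{GN}. By \eqref{sup}, $|\vartheta|\lesssim\rho$.

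Let $\alpha\in\cH$ have pure type. Then $\alpha'=\omega_\C\wedge\alpha$ lies in $\cH$, and it is pointwise orthogonal to $\Omega\wedge\alpha$ because their types differ. If $\varphi$ is a cutoff equal to $1$ for $\rho\le R$ and $0$ for $\rho\ge2R$, then
$$\langle\varphi\alpha',\alpha'\rangle=\langle\varphi\,\td\vartheta\wedge\alpha,\alpha'\rangle=-\langle\td\varphi\wedge\vartheta\wedge\alpha,\alpha'\rangle\longrightarrow0\qquad(R\to\infty).$$
Thus $\omega_\C\wedge$ annihilates $\cH$. The space $\cH$ is stable under conjugation and under the Hodge star. So the Lefschetz operator of the K\"ahler form $\re\omega_\C$ and its adjoint both annihilate $\cH$. Their commutator is the degree minus $\frac12\dim M$.
\end{proof}

\section{Holomorphic coordinates for distant clusters}\label{clusters}

Far from the origin, the centre of mass and total phase of a cluster of particles should move in a flat $\R^3\times S^1$. The next result gives the form of this statement that we need. For a holomorphic function $f$, let $V_f$ be the real vector field with $\omega_\C(V_f,\cdot)=\td f$. Then $V_f^{1,0}$ is holomorphic and $|V_f|=|\grad\re f|$.

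\begin{prop}\label{chart}
Let $y\in Y$. Let $B\subset\R^3$ be a bounded open set with $0\notin\overline B$, with no point of $y$ on $\partial B$, and with $\m=\m_B(y)>0$. There are a frame, a neighbourhood $U$ of $y$, and for large $R$ holomorphic functions $z$ and $e^w\neq0$ on $M(U,R)$ with the following properties.
\begin{enumerate}
\item[(i)] $(\re w,\re z,\im z)/R\to x_B(y')$ along any sequence converging to $y'\in U$.
\item[(ii)] $\td z(\xi)=0$ and $\td w(\xi)=-i\m$.
\item[(iii)] Up to errors which are uniformly $o(1)$ as $R\to\infty$, the gradients of $\re w,\re z,\im z$ are orthogonal of length $\sqrt\m$, and
$$\grad\re z=V_w,\qquad\grad\re w=-V_z.$$
\end{enumerate}
\end{prop}

\begin{proof}
Choose the frame so that both projections $p\mapsto p_2+ip_3$ and $p\mapsto p_1+ip_2$ are injective on the set consisting of $0$ and the points of $y$. Let $\Delta\subset\C$ be a union of small discs about the images, under the first projection, of the points of $y$ in $B$. For $U$ small and $R$ large, the eigenvalues of $\beta/R$ stay away from $\partial\Delta$. Let $P(s)$ be the Riesz projector of $\beta(s)$ for $R\Delta$, and let $F(s)$ be its image. Both are $\nabla'$-parallel, and $\int\tr P\,\td s=\m$. Set
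$$z=\int\tr(P\beta)\,\td s.$$

\emph{Step 1: the function $e^w$.} At each junction we construct an isomorphism $\det F^-\to\det F^+$. At $s_\sigma$, the map $C$ intertwines $\beta^-$ with $\beta^+-\zeta^c$, and $GC=\beta^-$ is invertible on $F^-$. Likewise $CG$ is invertible on $F^+$. So $C:F^-\to F^+$ is an isomorphism, and we take its determinant.

At $\lambda_i$ we use the triangles of \cite{Ta,NT}. Suppose $e=\dim F^+-\dim F^-\ge0$. Put $A=P^+|_{F^-}$ and $a=P^+I$, so that $\beta^+A-A\beta^-=aJ$. A $\beta^-$-invariant subspace of $F^-\cap\ker J$ is $\beta^+$-invariant with the same spectrum, so $A$ is the identity on it. Dually, no proper $\beta^+$-invariant subspace of $F^+$ contains both $a$ and $AF^-$.

If $a\in AF^-$, then $AF^-$ is invariant, so $A$ is onto. Otherwise $\ker A$ is an invariant subspace of $\ker J$, so it is zero. In both cases $A$ is injective. The subspaces
$$AF^-+\mathrm{span}\{(\beta^+)^ja:j<l\},\qquad l=0,1,\dots,$$
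increase strictly until they reach $F^+$. Hence
$$\textstyle\bigwedge f_j\longmapsto\bigwedge Af_j\wedge a\wedge\beta^+a\wedge\dots\wedge(\beta^+)^{e-1}a$$
is an isomorphism $\det F^-\to\det F^+$. If $e<0$, apply this construction to the transposed data and transpose the result.

Compose these isomorphisms with the $\nabla'$-parallel transport of $\det F$, once around the circle. The result is a non-zero number $e^w$. Both $z$ and $e^w$ are holomorphic in $(\nabla',\beta,I,J,C,G)$ and invariant under complex gauge transformations, so they are holomorphic on $M(U,R)$. Property (ii) is immediate.

\emph{Step 2: values.} By \eqref{sup}, the junction data $\beta^\pm/R$ and $(I,J,C,G)/\sqrt R$ range over a compact set on which the isomorphisms of Step 1 are continuous and non-zero. So the logarithms of their norms are $O(\log R)$. Parallel transport contributes $\int\tr(P_FX_1)\td s$ to $\re w$, where $P_F$ is the orthogonal projector onto $F$. In the interior of a segment, both $P$ and $P_F$ approach the spectral projector of the limiting commuting triple. Dominated convergence gives (i).

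\emph{Step 3: gradients.} For a tangent vector, $\td z=\int\tr(P\,\delta\beta)\td s$, and the integrand is constant on each segment. We may therefore average it over a compact part of the interior, where $|P|^2\to\tr P$. The Cauchy--Schwarz inequality gives
$$|\grad\re z|^2\le\m+o(1).$$
Let $z'$ be the same function constructed from $X_1+iX_2$. It is holomorphic for another complex structure and obeys the same bound. The function $\re w-\re z'$ is harmonic, and it is $o(R)$ by (i). After shrinking $U$, this holds on a ball of radius comparable to $R$ about each point of $M(U,R)$. Since $M$ is complete and Ricci-flat, the Cheng--Yau estimate \cite{CY} shows that its gradient is $o(1)$. Thus
$$|\grad\re w|^2\le\m+o(1).$$

The vector $V_z$ is represented by the variation $\delta\nabla'=P$, with all other complex data fixed. Hence $\td w(V_z)=-\m$, and so $\td z(V_w)=\m$. These identities make the two bounds above sharp, and they are near-equality cases of Cauchy--Schwarz. This gives the lengths and the two formulas in (iii). Orthogonality follows from $\td z(V_z)=0$ and the Cauchy--Riemann equations.
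\end{proof}

\section{Deforming the de Rham complex}\label{deform}

From now on all forms are invariant. For $t>0$ put
$$\td_t=\td+t\iota_\xi,\qquad D_t=\td_t+\td_t^*=D+t\hat c,\qquad\hat c=\iota_\xi+\xi^\flat\wedge.$$
Then $\td_t^2=0$. The operator $D_t$ is self-adjoint on $\Dom D$ and exchanges even and odd forms.

\begin{prop}\label{index}
There is $R_0$, independent of $t$, such that
\begin{equation}\label{confine}
t\|u\|\lesssim\|D_tu\|+\|u/\rho\|
\end{equation}
for $u\in\Dom D$ supported in $\{\rho\ge R_0\}$. For every $t>0$, the operator $D_t$ from even to odd forms is Fredholm of index $\chi(M)$.
\end{prop}

\begin{proof}
Cover $\{1\le|y|\le2\}$ by finitely many sets $U$ given by Proposition \ref{chart}. On $M(U,R)$, the form $-\m^{-1}\td\im w$ is closed, invariant and bounded, and it takes the value $1$ on $\xi$. Patch these forms, for all large dyadic $R$, by an invariant partition of unity with gradients $\lesssim1/\rho$. This gives an invariant 1-form $\eta$ on $\{\rho\ge R_0\}$ with
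$$\eta(\xi)=1,\qquad|\eta|\lesssim1,\qquad|\td\eta|\lesssim1/\rho.$$
Apply the identity $\{\td_t,\eta\wedge\}=t+\td\eta\wedge$ to $u$ and pair with $u$. Since $\|D_tu\|^2=\|\td_tu\|^2+\|\td_t^*u\|^2$, we obtain \eqref{confine}. With local elliptic estimates, this shows that $D_t$ is Fredholm. Its kernel is the cohomology of $\td_t$ on $L^2$ forms.

The zero set $Z$ is compact because $\eta(\xi)=1$. Extend $\eta$ to $M\setminus Z$ by patching with $\xi^\flat/|\xi|^2$. Wedge product with $h=\eta\wedge(t+\td\eta)^{-1}$ satisfies $\{\td_t,h\}=1$, and it is bounded outside any neighbourhood of $Z$. Let $\varphi$ be an invariant compactly supported function equal to $1$ near $Z$. Then $1-\{\td_t,(1-\varphi)h\}$ is a homotopy equivalence from the $L^2$ complex to its compactly supported subcomplex. By the localization theorem \cite{AB,W1}, the cohomology of the latter is $H^*(Z)$, with its usual parity. The index is therefore $\chi(Z)=\chi(M)$.
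\end{proof}

\section{A Liouville theorem at infinity}\label{liouville}

\subsection{The limiting operator}
Fix sequences $R_n\to\infty$ and $t_n>0$ with $t_nR_n$ bounded, and put $A_n=R_nD_{t_n}$. We use the ultrapower of a sequence of self-adjoint operators (compare \cite{KZ}).

Fix a non-principal ultrafilter. Let $\mathcal K$ be the Hilbert space of bounded sequences $[u_n]$ of invariant $L^2$ forms, with inner product $\lim\langle u_n,u_n'\rangle$, modulo null vectors. Let $\Pi$ be the strong limit, as $\Lambda\to\infty$, of the projections $[1_{\{|A_n|\le\Lambda\}}]$. The operator $[(A_n+i)^{-1}]$ vanishes on $\ker\Pi$. On $\Pi\mathcal K$ it is the resolvent of a self-adjoint operator $\D$, and
$$\Dom\D=\{[u_n]:\|A_nu_n\|\text{ is bounded}\},\qquad\D[u_n]=\Pi[A_nu_n].$$
If a bounded operator on $\mathcal K$ and its adjoint preserve $\Dom\D$, then they commute with $\Pi$.

By \eqref{cutoff}, $f\mapsto[f_{R_n}]$ is a representation of $C_c^\infty(Y)$ which preserves $\Dom\D$. It extends to bounded Borel functions on $Y$, so vectors have supports in $Y$. The commutator $[\D,f]$ is the compression by $\Pi$ of Clifford multiplication by $R_n\td f_{R_n}$. It commutes with functions, and
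\begin{equation}\label{lip}
\|[\D,f]u\|\lesssim\big\||\td f|\,u\big\|.
\end{equation}
In particular $\D$ does not enlarge compact supports. Write $\cE(u,u')=\langle\D u,\D u'\rangle$.

\subsection{Translation invariance}
Let $B=\{r_1<|p|<r_2\}$ with $r_1>0$. Let $\cO\subset Y$ be the open set of configurations with no point on $\partial B$ and with a given mass $\m>0$ in $B$. On $\cO$ put $x=x_B/\sqrt\m$ and $r=|x|$. Let $\cD$ be the space of vectors in $\Dom\D$ with compact support in $\cO$.

\begin{lemma}\label{clifford}
On vectors compactly supported in $\cO$, the operators $c_a=[\D,x_a]$ are skew-adjoint and satisfy
$$\{c_a,c_b\}=-2\delta_{ab},\qquad[\D,\varphi(x)]=\sum_ac_a\,\frac{\partial\varphi}{\partial x_a}.$$
They preserve $\cD$, and $\cE(c_au,c_au')=\cE(u,u')$ for $u,u'\in\cD$.
\end{lemma}

\begin{proof}
By a partition of unity we may work in a set $U$ given by Proposition \ref{chart}, and in its frame. By (i), the functions $(\re w,\re z,\im z)/(R_n\sqrt\m)$ represent $x$. Consider Clifford multiplication by $\td\re w$, $\td\re z$ and $\td\im z$. We claim that each of these operators $T$, and its adjoint, preserves $\cD$ and satisfies
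\begin{equation}\label{sym}
\cE(Tu,u')=\cE(u,T^*u').
\end{equation}
Granting this, they commute with $\Pi$, they are the operators $\sqrt\m\,c_a$, and the lemma follows from (iii). The claimed property is stable under linear combinations, adjoints and complex conjugation. So it suffices to prove it for $T=\td z\wedge$ and $T=\td w\wedge$.

Write $\td_t=Q+\overline Q$, where $Q=\bar\partial+t\iota_{\xi^{1,0}}$ and $Q^2=0$. Since $\xi$ is Hamiltonian and Killing, the K\"ahler identities give $\{Q,\overline Q{}^*\}=0$ and $\{Q,Q^*\}=\{\overline Q,\overline Q{}^*\}$. Hence $Q_n=\sqrt2R_nQ$ satisfies $\{Q_n,Q_n^*\}=A_n^2$. For $u=[u_n]$ with $A_nu_n$ bounded, put $\bQ u=\Pi[Q_nu_n]$ and $\bQ^*u=\Pi[Q_n^*u_n]$. As $Q_n$ commutes with the spectral projections of $A_n^2$, these are well defined, and
$$\cE(u,u')=\langle\bQ u,\bQ u'\rangle+\langle\bQ^*u,\bQ^*u'\rangle.$$

Different representatives may be used for $\bQ$ and $\bQ^*$. To be precise, suppose $u=[u_n]=[u_n']$ with $Q_nu_n$ and $Q_n^*u_n'$ bounded. Add the component of $u_n$ orthogonal to $\ker Q_n$ to the component of $u_n'$ in $\ker Q_n$. This gives a representative $u_n''$ with $Q_nu_n''=Q_nu_n$ and $Q_n^*u_n''=Q_n^*u_n'$. So $u\in\Dom\D$, and $\bQ u$ and $\bQ^*u$ are computed by $u_n$ and $u_n'$ respectively.

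Now $T$ is wedge product with an invariant holomorphic 1-form. By (ii), $\{Q_n,T\}$ is a bounded sequence of constants, with limit $\kappa$ say. By (iii), $T^*$ differs by $o(1)$ from contraction with an invariant holomorphic vector field, and this contraction anticommutes with $Q_n$. The previous paragraph therefore shows that $T$ and $T^*$ preserve $\cD$, so that they commute with $\Pi$, and that
$$\{\bQ,T\}=\kappa,\qquad\{\bQ^*,T\}=0,\qquad\{\bQ,T^*\}=0,\qquad\{\bQ^*,T^*\}=\bar\kappa.$$
Both sides of \eqref{sym} are then equal to
$\kappa\langle u,\bQ u'\rangle-\langle T\bQ u,\bQ u'\rangle-\langle T\bQ^*u,\bQ^*u'\rangle$.
\end{proof}

These relations say that $\D$ is the Dirac operator of $\R^3$ plus an anticommuting, translation invariant operator. In Appendix \ref{hardy} we deduce the following.

\begin{lemma}\label{weighted}
Let $W>0$ be smooth on $(0,\infty)$, with $0\le rW'/W\le\frac54$. Every $u\in\cD$ satisfies $1_{\{x=0\}}u=0$ and
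$$\|Wu/r\|\le16\,\|W\D u\|.$$
\end{lemma}

\subsection{Removing the singular strata}
A \emph{local solution} $u$ on $Y\setminus0$ is a compatible family of vectors $fu\in\Dom\D$, for $f\in C_c^\infty(Y\setminus0)$, such that $\D(fu)=[\D,f]u$.

\begin{prop}\label{vanish}
Let $u$ be a local solution with
$$\|1_{\{L\le|y|\le2L\}}u\|\lesssim\max(L,L^{-1})^{1/8}\qquad\text{for all }L>0.$$
Then $u=0$.
\end{prop}

\begin{proof}
Let $\m(y)$ be the mass in $\R^3\setminus0$. This function is lower semicontinuous, takes finitely many values, and is positive for $y\ne0$. Suppose $u\neq0$. Let $\m_0$ be the largest value for which the restriction $u_0$ of $u$ to $Y_0=\{\m=\m_0\}$ is non-zero.

Call $f\in C_c^\infty(Y\setminus0)$ \emph{good} if
\begin{itemize}
\item $fu_0\in\Dom\D$ and $\D(fu_0)=[\D,f]u_0$;
\item $fu_0$ is a limit, in the graph norm, of vectors compactly supported in $Y_0\cap\operatorname{supp}f$.
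\end{itemize}
Functions supported in the open set $\{\m\ge\m_0\}$ are good, since $u=u_0$ there. We show by descending induction that every $f$ is good.

Let $0<\m'<\m_0$, and assume that functions supported in $\{\m>\m'\}$ are good. By a partition of unity, it suffices to treat $f$ supported in a small neighbourhood $U$ of a point with $\m(y)=\m'$. Choose $r_2$ and $U$ so that configurations in $U$ have no point on the sphere $|p|=r_2$, and have mass $\m'$ outside it. On $U$ define
$$\tau^2=\sum_{|p|<r_2}|p|^2,\qquad x=(\m_0-\m')^{-1/2}\,x_{\{|p|<r_2\}},\qquad r=|x|.$$
Then $r\lesssim\tau$, and $\m>\m'$ exactly where $\tau>0$.

Any compact subset of $Y_0\cap U$ lies in one of the sets $\cO$ above, for small $r_1$, and on it the two definitions of $x$ agree. So Lemma \ref{weighted} applies to vectors supported on such a subset, and hence to their limits in the graph norm.

Let $\varphi$ vanish on $[0,1]$ and equal $1$ on $[2,\infty)$. The function $\varphi(\tau/\delta)f$ is good. Apply the lemma to $\varphi(\tau/\delta)fu_0$ with $W=r(r^2+\epsilon^2)^{-1/2}$. Since $W\le1$ and $W\lesssim\tau/\epsilon$, \eqref{lip} gives
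$$\big\|(r^2+\epsilon^2)^{-1/2}\varphi(\tau/\delta)fu_0\big\|\lesssim\|[\D,f]u_0\|+\epsilon^{-1}\|1_{\{\delta\le\tau\le2\delta\}}fu_0\|.$$
Let $\delta\to0$ and then $\epsilon\to0$. We find $\|fu_0/r\|<\infty$, and so $\|fu_0/\tau\|<\infty$. By \eqref{lip}, $\varphi(\tau/\delta)fu_0\to fu_0$ in the graph norm. Thus $f$ is good, and the induction is complete.

Finally take $x=\m_0^{-1/2}x_{\R^3}$, so that $r\lesssim|y|$. Apply Lemma \ref{weighted} in the same way to $fu_0$, where
$$f=\varphi(|y|/\delta)\big(1-\varphi(|y|/L)\big),\qquad W=r^{5/4}(1+r^2)^{-1/4}.$$
The growth assumption gives
$$\|Wfu_0/r\|\lesssim\delta^{\frac54-1-\frac18}+L^{\frac34-1+\frac18}.$$
Letting $\delta\to0$ and $L\to\infty$ shows that $u_0$ vanishes on $\{x\ne0\}$. It also vanishes on $\{x=0\}$, by the first part of the lemma. This is a contradiction.
\end{proof}

\section{Counting harmonic forms and the partition function}\label{count}

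\subsection{Zero modes do not escape}

\begin{prop}\label{compact}
Let $t_n\to0$, and let $u_n$ be invariant forms with $\|u_n\|=1$ and $\|D_{t_n}u_n\|=o(t_n)$. Then a subsequence converges in $L^2$ to an element of $\cH$.
\end{prop}

\begin{proof}
Choose $\kappa_n>0$ with $\kappa_n\to0$ and $\|D_{t_n}u_n\|\le\kappa_n^2t_n$. For $R=1,2,4,\dots$ put
$$a_n(R)=\|u_n\|_{L^2(R\le\rho\le2R)},\qquad b_n(R)=R^{-1/8}+\kappa_n(t_nR)^{1/8}.$$
We claim that $a_n(R)/b_n(R)$ is bounded in $n$ and $R$. Otherwise, along a subsequence, its maximum over $R$ tends to infinity. Let it be attained at $R_n$. Since $a_n\le1$, we have $R_n\to\infty$. Maximality gives
\begin{equation}\label{growth}
a_n(LR_n)\le\max(L,L^{-1})^{1/8}a_n(R_n),\qquad\kappa_n(t_nR_n)^{1/8}=o(a_n(R_n)).
\end{equation}
Applying \eqref{confine} to $u_n$ cut off near $\rho=R_n$, we obtain
$$t_na_n(R_n)\lesssim\kappa_n^2t_n+a_n(R_n)/R_n.$$
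If $t_nR_n\ge1$, the first term on the right is $o(t_na_n(R_n))$. Hence $t_nR_n$ is bounded.

By \eqref{growth} again, $R_n\|D_{t_n}u_n\|=o(a_n(R_n))$. So $u_n/a_n(R_n)$ defines a non-zero local solution on $Y\setminus0$, with the growth required in Proposition \ref{vanish}. This contradiction proves the claim.

Summing the claim over dyadic scales gives, for any $R_1$ and $\Lambda$,
$$\|u_n\|_{L^2(R_1\le\rho\le\Lambda/t_n)}\lesssim R_1^{-1/8}+\kappa_n\Lambda^{1/8}.$$
Applying \eqref{confine} beyond this range gives
$$\|u_n\|_{L^2(\rho\ge\Lambda/t_n)}\lesssim\kappa_n^2+\Lambda^{-1}.$$
So no $L^2$ mass is lost at infinity. Since $\|Du_n\|\to0$, local elliptic estimates and Rellich's lemma finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{middle}, $\cH$ consists of invariant forms of the middle degree, which is even. Proposition \ref{compact} therefore gives $c>0$ such that, for all small $t$,
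\begin{equation}\label{gap}
\|D_tu\|\ge ct\|u\|
\end{equation}
for odd $u$. So $\ker D_t$ is even, and it has dimension $\chi(M)$ by Proposition \ref{index}. The non-zero spectra of $D_t^2$ on even and odd forms agree. Hence \eqref{gap} also holds for even $u\perp\ker D_t$.

As $t\to0$ along a subsequence, orthonormal bases of $\ker D_t$ converge to an orthonormal system in $\cH$, by Proposition \ref{compact}. Thus $\dim\cH\ge\chi(M)$.

Conversely, let $\alpha_1,\dots,\alpha_l\in\cH$ be orthonormal. The forms $\hat c\alpha_i$ are odd, so they are orthogonal to $\ker D$. Given $\epsilon>0$, there are therefore invariant, compactly supported even forms $\phi_i$ with $\|D\phi_i-\hat c\alpha_i\|\le\epsilon$. Then
$$\|D_t(\alpha_i-t\phi_i)\|\le\epsilon t+O(t^2).$$
For $\epsilon$ small and then $t$ small, the $\alpha_i-t\phi_i$ span an $l$-dimensional space whose non-zero elements all violate \eqref{gap}. This space meets $(\ker D_t)^\perp$ trivially, so $l\le\chi(M)$.
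\end{proof}

\subsection{The partition function}
Fix the junctions, and a level which is generic for every $v$. Write $M_v$ for the moduli space with ranks $v$. The exponents in
$$Z(q,\mathsf u)=\sum_v\dim\cH(M_v)\,q^{v_0}\prod_{\sigma}\mathsf u_\sigma^{v_\sigma-v_{\sigma+1}}$$
record the instanton number and the first Chern class.

\begin{cor}\label{partition}
We have
$$Z(q,\mathsf u)=\prod_{i=1}^N\Bigg(\prod_{l\ge1}(1-q^l)^{-k}\sum_{\substack{a\in\Z^k\\ \sum a_\sigma=0}}q^{\frac12|a|^2+a_0+\dots+a_{\sigma_i-1}}\prod_\sigma\mathsf u_\sigma^{a_\sigma}\Bigg).$$
\end{cor}

\begin{proof}
Quiver varieties with generic parameters and the same dimension vectors are diffeomorphic \cite{N}. Colour the box $(b,b')$ of the $i$th of $N$ partitions by $\sigma_i+b'-b$ modulo $k$. Then $\chi(M_v)$ is the number of $N$-tuples of partitions with $v_\sigma$ boxes of each colour $\sigma$ \cite{FM}. By Theorem \ref{main}, $Z$ is a product of $N$ sums over single partitions.

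A partition is determined by its $k$-core and by its $k$-quotient, which is a $k$-tuple of partitions. Each box of the quotient adds $1$ to every $v_\sigma$. The cores correspond bijectively to the vectors $a\in\Z^k$ of sum zero, through $a_\sigma=v_\sigma-v_{\sigma+1}$, and they have $v_{\sigma_i}=\frac12|a|^2$ \cite{GKS}. Since $v_0=v_{\sigma_i}+a_0+\dots+a_{\sigma_i-1}$, the formula follows.
\end{proof}

Up to a monomial, the $i$th factor is the character of $k$ free complex fermions in the sector of charge $\sigma_i$. So $Z$ is the character of one charge sector of $Nk$ fermions, in agreement with \cite{DHSV,W2}. At $\mathsf u=1$, each factor is a power of $q$ times a theta series of a coset of the lattice $A_{k-1}$, divided by the $k$th power of Dedekind's eta function. Hence $Z(q,1)$ is a power of $q$ times a modular form of weight $-N/2$ for a congruence subgroup, with a multiplier and with poles at the cusps.

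\begin{remark}
Bows whose rank jumps at some $\lambda_i$ describe instantons with other magnetic charges at infinity. They involve Nahm poles and are not covered here. The proof also uses the hyperk\"ahler structure throughout, so it says nothing about non-Abelian instantons on the Chen-Teo geometry itself.
\end{remark}

\appendix

\section{A priori bounds for the bow equations}\label{apriori}

We prove Proposition \ref{bounds}. The first step is a convexity argument in the style of Donaldson \cite{D}. On a segment the eigenvalues $z_l$ of $\beta$ are constant, so $|z_l|\lesssim\rho$. By \eqref{nahm}, the function $\nu=|\beta|^2-\sum|z_l|^2$ satisfies
$$\nu''=|[\beta,\beta^*]|^2+4|[X_1,\beta]|^2.$$
Henrici's inequality \cite{He} states that $\nu\lesssim|[\beta,\beta^*]|$, so $\nu''\gtrsim\nu^2$. On an interval $(s',s'')$, comparison with a large multiple of $(s-s')^{-2}(s''-s)^{-2}$ gives $\nu\lesssim d^{-2}$. By Schur's triangular form, $\beta$ is the sum of a normal matrix of norm $\lesssim\rho$ and a matrix of norm $\lesssim d^{-1}$. This holds in every frame. It gives \eqref{comm}, and also
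\begin{equation}\label{interior}
|X|\lesssim\rho+d^{-1}.
\end{equation}

Let $\Lambda$ be the left side of \eqref{sup}, and suppose that $\Lambda/\rho\to\infty$ along a sequence. By \eqref{interior}, a definite fraction of $\Lambda$ is attained within distance $O(1/\Lambda)$ of some junction. Centre $s$ there and multiply it by $\Lambda$. Divide $X$ by $\Lambda$ and the junction maps by $\sqrt\Lambda$. A subsequence converges to a non-zero solution on $\R$, with a single junction of level zero at $s=0$. In the limit $\beta$ is nilpotent and $|X|\lesssim1/|s|$. We show that no such solution exists.

Let $P$ be the orthogonal projector onto a $\nabla'$-parallel, $\beta$-invariant subbundle over $\R\setminus0$. The function $\psi=\tr(PX_1)$ tends to $0$ at $\pm\infty$, and away from $s=0$,
\begin{equation}\label{mono}
\psi'=2|(1-P)X_1P|^2+\tfrac12|P\beta(1-P)|^2.
\end{equation}
If the jump of $\psi$ at $0$ is non-negative, then $\psi$, its jump, and both terms in \eqref{mono} vanish. If this holds for all members of a complete flag, then $\beta$ and $X_1$ are diagonal. It follows that $\beta=0$ and $X_1=0$.

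Suppose the junction is of type \eqref{jump}. As $\tr X_1$ is locally constant, it vanishes, so $|I|=|J|$. Since $\beta^\pm$ are nilpotent,
$$1-J(z-\beta^-)^{-1}I=\det(z-\beta^+)/\det(z-\beta^-)=1.$$
So the span $F_0$ of the vectors $(\beta^-)^lI$ lies in $\ker J$. Take a complete $\beta^-$-invariant flag through $F_0$. It is also $\beta^+$-invariant, and we extend it by parallel transport. The jump of $\psi$ is $\frac12|PI|^2$ for members contained in $F_0$, and $\frac12|J(1-P)|^2$ for members containing $F_0$. Hence $X=0$. The member $F_0$ gives $I=0$, and so $J=0$.

Suppose the junction is of type \eqref{edge}. Since $GC$ is nilpotent, $E^-\oplus E^+$ has a complete flag of graded subspaces preserved by $C$ and $G$. The jump of $\psi$ is
$$\tfrac12|P^+C(1-P^-)|^2+\tfrac12|P^-G(1-P^+)|^2.$$
Hence $X=0$, and $E^-\oplus E^+$ splits into graded lines preserved by $C$ and $G$. This forces $C=G=0$.

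In both cases the limit is zero. This contradiction proves \eqref{sup}.

\section{A weighted Hardy inequality}\label{hardy}

We deduce Lemma \ref{weighted} from Lemma \ref{clifford}. On $\cD$ define
$$\partial_a=-\tfrac12\{\D,c_a\},\qquad D_x=\sum_ac_a\partial_a,\qquad D'=\D-D_x.$$
The operator $\partial_a$ is skew-symmetric, and $[\partial_a,\varphi(x)]=\partial\varphi/\partial x_a$. The identity
$$\cE(x_au,u')-\cE(u,x_au')=-2\langle\partial_au,u'\rangle,$$
together with the invariance of $\cE$ under $c_b$, shows that $\partial_a$ commutes with $c_b$. Consequently $D'$ is symmetric, commutes with functions of $x$, and anticommutes with each $c_a$.

Write $\D=\sum_{\mu=0}^3T_\mu$, with $T_0=D'$ and $T_a=c_a\partial_a$. Conjugation by $c_b$ fixes $T_b$ and reverses the signs of the other three terms. The six pairs $\mu<\nu$ thus transform by six distinct non-trivial characters of $(\Z/2)^3$. Since $\cE$ is invariant,
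$$\langle T_\mu u,T_\nu u'\rangle+\langle T_\nu u,T_\mu u'\rangle=0\qquad(\mu\ne\nu).$$
Replacing $u'$ by suitable Clifford multiples, we get
\begin{equation}\label{parts}
\langle\partial_au,\partial_bu'\rangle=\langle\partial_bu,\partial_au'\rangle,\qquad\langle\partial_au,D'u'\rangle=-\langle D'u,\partial_au'\rangle.
\end{equation}
In other words, the $\partial_a$ commute with each other and with $D'$ in the sense of quadratic forms. So we may integrate by parts as on $\R^3$.

Expanding $\sum_a\|(\partial_a+\frac12x_a(r^2+\epsilon^2)^{-1})u\|^2\ge0$ gives
$$\|(r^2+\epsilon^2)^{-1/2}u\|^2\le4\sum_a\|\partial_au\|^2.$$
Therefore $1_{\{x=0\}}u=0$ and $\|u/r\|<\infty$. Cutting off near $x=0$ then converges in the graph norm, so we may assume that $u$ vanishes near $x=0$.

Put $c_r=\sum x_ac_a/r$, $\partial_r=\sum x_a\partial_a/r$ and $L_{ab}=x_a\partial_b-x_b\partial_a$. Dirac's spin-orbit operator
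$$K=1+\sum_{a<b}c_ac_bL_{ab}$$
is symmetric and commutes with functions of $r$. It satisfies the usual identities
$$Kc_r=-c_rK,\qquad D_x=c_r\Big(\partial_r+\frac1r-\frac Kr\Big),\qquad\|Ku\|^2-\langle u,Ku\rangle=\sum_{a<b}\|L_{ab}u\|^2.$$
Applying the last one to $u$ and to $c_ru$, and using the definition of $K$, we find
\begin{equation}\label{K}
|\langle u,Ku\rangle|\le\|Ku\|^2,\qquad\|u\|\le(1+\sqrt6)\|Ku\|\le4\|Ku\|.
\end{equation}
These inequalities remain true with any non-negative radial weight.

Let $\phi=W^2/r$, so that $|r\phi'|\le\frac32\phi$. The operator $\phi c_rK$ is symmetric, and its coefficients are odd in the $c_a$. By \eqref{parts}, $\re\langle D'u,\phi c_rKu\rangle=0$. Since $\partial_r+1/r$ is skew-symmetric and commutes with $K$ as a form,
$$-\re\langle\D u,\phi c_rKu\rangle=\Big\langle Ku,\frac\phi rKu\Big\rangle+\frac12\langle u,\phi'Ku\rangle\ge\frac14\|WKu/r\|^2,$$
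where the last step uses \eqref{K}. The left side is at most $\|W\D u\|\,\|WKu/r\|$. Hence
$$\|Wu/r\|\le4\|WKu/r\|\le16\|W\D u\|,$$
which proves Lemma \ref{weighted}.

\end{document}
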